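\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Gauss curvature bounded away from zero]{Complete Nonconvex Hypersurfaces with Gauss Curvature Bounded Away from Zero in Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ we construct a complete nonconvex hypersurface in $\R^{n+1}$ whose Gauss--Kronecker curvature satisfies $|K|\geq 1$, in contrast with Efimov's theorem for $n=2$. In $\R^4$ the hypersurface can be embedded and algebraic, with $K$ uniformly as close to $-1$ as desired.
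\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the extension of Efimov's theorem to higher dimensions: we ask whether a complete hypersurface $\Sigma$ in $\R^{n+1}$ has to be convex when its Gauss--Kronecker curvature
\[ K=\kappa_1\cdots\kappa_n \]
satisfies
\begin{equation}\label{eqn1}
|K|\geq 1\quad\mbox{on}\quad\Sigma .
\end{equation}
Here $\kappa_1,\ldots,\kappa_n$ are the principal curvatures. Hypersurfaces are always smooth, connected, oriented and without boundary. Under \eqref{eqn1} the second fundamental form has a constant signature $(a,b)$, where $a$ and $b$ count the positive and negative principal curvatures. If $ab=0$, a complete $\Sigma$ is the boundary of a convex set. The question is whether $ab\neq 0$ can occur.

For $n=2$ it cannot. Hilbert \cite{Hil} excluded complete surfaces with $K=-1$, Heinz \cite{Hei} excluded entire graphs with $K\leq -1$, and Efimov \cite{Efi} excluded all complete surfaces with $K\leq -1$. When $n\geq 3$, the role of the curvature of a surface can be played by the scalar curvature, the Ricci curvature or $K$. Okayasu \cite{Oka} found a complete hypersurface in $\R^4$ with constant negative scalar curvature. On the other hand, the Ricci curvature cannot be bounded above by a negative constant on an entire graph (Chern \cite{Che}), nor on a complete hypersurface in $\R^4$ (Smyth--Xavier \cite{SX}).

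For $K$, the closest result known to us is the principal curvature theorem of \cite{SX}. It says that if the principal curvatures of a complete hypersurface take both signs, then their positive values and their negative values both accumulate at $0$. Hence a complete hypersurface satisfying \eqref{eqn1} is convex, in any dimension, \emph{provided that its second fundamental form is bounded}. Rotational hypersurfaces with constant $K$, including analogues of the pseudosphere, were studied by Liu--Dai \cite{LD}. We have not found the unrestricted question answered in the published literature. Our main result answers it in every dimension.

\begin{thm}\label{Theorem1}
For every $n\geq 3$ there exists a properly immersed, hence complete, hypersurface in $\R^{n+1}$ with $|K|\geq 1$ whose second fundamental form is indefinite at every point. If $n$ is odd, or if $n\equiv 2\pmod 4$ and $n\geq 22$, there exists such a hypersurface with $K\leq -1$.
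\end{thm}

Thus \eqref{eqn1} forces convexity only for $n=2$. In most dimensions, not even an arbitrarily tight pinching of $K$ restores it.

\begin{thm}\label{Theorem2}
Let $n=m(2j+1)$, where $m\in\{1,2,4,8\}$ and $j\geq 1$. For every $\epsilon>0$ there exists a properly embedded real algebraic hypersurface in $\R^{n+1}$, diffeomorphic to $\R^{n-m}\times\Sp^m$ and of finite volume, whose second fundamental form is indefinite and which satisfies
\[ 1\leq |K|\leq 1+\epsilon . \]
\end{thm}

For $n=3$ the example is a dilate of
\[ \Big\{(z,w)\in\mathbb{C}^2 \;\Big|\; \big|w-\tfrac12 z^2\big|^2\,(1+|z|^2)^5=a^2\Big\},\qquad 0<a\ll 1 . \]

The hypersurfaces of Theorem \ref{Theorem2} are thin tubes around quadratic graphs. Such a tube needs an $(m+1)$-dimensional linear space of symmetric matrices of size $n-m$ whose nonzero members are invertible. We take these spaces from Clifford systems, as in Ferus--Karcher--M\"unzner \cite{FKM}. By Adams--Lax--Phillips \cite{ALP}, no such space exists for $n=4$ or $n=8$ and any $m\geq 1$. Tubes of this kind also never give $K<0$ for even $n$. These are the main difficulties in Theorem \ref{Theorem1}.

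To overcome them, we replace the spherical cross section of the tube by a noncompact hypersurface in $\R^5$ whose normals fill only half of $\Sp^4$. It comes from Cartan's isoparametric family \cite{Car}, by the equivariant method used in \cite{HL,Oka}. The matrices are then allowed to degenerate on part of the boundary of that half. We make up for the resulting loss of curvature by sharpening the end of the cross section in the degenerate normal directions.

Two related questions are not settled here. We do not solve the equation $K=\mathrm{const}$. For even $n$ with $4\mid n$ or $n\leq 18$, our examples have $K\geq 1$, and we do not know whether $K\leq -1$ is possible.

Section 2 contains a formula for $K$ and the Clifford systems we need. Theorem \ref{Theorem2} is proved in section 3. The invariant cross section is described in section 4 and sharpened in section 5. The proof of Theorem \ref{Theorem1} is completed in section 6.

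\section{Hypersurfaces with Prescribed Slices}

We describe a hypersurface in $\R^p\times\R^{k+1}$ by the support functions of its slices $\{x=\mathrm{const}\}$. Put $n=p+k$.

\begin{lemma}\label{Lemma1}
Let $H(x,\eta)$ be a smooth function on an open subset of $\R^p\times(\R^{k+1}\setminus\{0\})$, positively homogeneous of degree one in $\eta$. For $|\eta|=1$, suppose that $r=D^2_\eta H|_{\eta^\perp}$ is invertible. Then $\Phi(x,\eta)=(x,D_\eta H)$, $|\eta|=1$, is an immersion. For one of the two orientations its second fundamental form is a positive multiple of $(-D_x^2H)\oplus r$, and
\begin{equation}\label{eq2-1}
|K|=\frac{|\det D_x^2H|}{|\det r|\,\big(1+|D_xH|^2\big)^{(n+2)/2}} .
\end{equation}
\end{lemma}

\begin{proof}
We have $d\Phi=(dx,\,H_{\eta x}\,dx+r\,d\eta)$, so $\Phi$ is an immersion. Euler's relation gives $\langle H_{\eta x}\,dx,\eta\rangle=\langle D_xH,dx\rangle$. Hence $\nu=(-D_xH,\eta)$ is a normal vector. The mixed terms cancel in
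\[ \langle d\Phi,d\nu\rangle=-D_x^2H(dx,dx)+r(d\eta,d\eta), \]
and the second fundamental form with respect to $-\nu/|\nu|$ is this expression divided by $|\nu|$.

The orthogonal projection of $\nu^\perp$ onto $\R^p\times\eta^\perp$ has Jacobian $1/|\nu|$, and its composition with $d\Phi$ has determinant $\det r$. So the volume element is $|\nu|\,|\det r|\,dx\,d\eta$, and \eqref{eq2-1} follows.
\end{proof}

Let $\mathbb{F}$ be the real numbers, complex numbers, quaternions or octonions, and let $m=\dim_\R\mathbb{F}$. For $\eta=(a,u)\in\R\times\mathbb{F}=\R^{m+1}$ define
\[ P_\eta(x_1,x_2)=(ax_1+\bar u x_2,\;ux_1-ax_2),\qquad (x_1,x_2)\in\mathbb{F}^2 . \]
Taking $j$ copies, we obtain a linear map $P:\R^{m+1}\to\Sym(\R^{2mj})$ with
\begin{equation}\label{eq2-2}
P_\eta^2=|\eta|^2I,\qquad \operatorname{tr}P_\eta=0 .
\end{equation}
In particular, $P_\eta$ has signature $(mj,mj)$ for $\eta\neq 0$.

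\section{Algebraic Hypersurfaces with Pinched Curvature}

\begin{proof}[Proof of Theorem \ref{Theorem2}]
Let $p=2mj$. Define $q:\R^p\to\R^{m+1}$ by $\langle q(x),\eta\rangle=\frac12\langle P_\eta x,x\rangle$. For $a>0$ let
\[ R(x)=a\,(1+|x|^2)^{-(n+2)/(2m)},\qquad \Sigma_a=\big\{(x,y)\;\big|\;|y-q(x)|=R(x)\big\}. \]
This is a properly embedded copy of $\R^p\times\Sp^m$, defined by the polynomial equation $|y-q(x)|^{2m}(1+|x|^2)^{n+2}=a^{2m}$.

Apply Lemma \ref{Lemma1} to $H=\langle q(x),\eta\rangle+R(x)|\eta|$. We have
\[ r=R\,I,\qquad D_xH=P_\eta x+DR,\qquad D_x^2H=P_\eta+D^2R, \]
and $|DR|+|D^2R|\leq Ca$ on $\R^p$. By \eqref{eq2-2}, uniformly on $\Sigma_a$ as $a\to0$,
\[ |\det D_x^2H|=1+O(a),\qquad 1+|D_xH|^2=(1+|x|^2)\big(1+O(a)\big). \]
Therefore \eqref{eq2-1} gives $|K|=a^{-m}(1+O(a))$, and the signature is $(m+mj,mj)$ for small $a$. The volume element is at most $C(1+|x|^2)^{-(n+1)/2}\,dx\,d\eta$, which is integrable. It remains to fix a small $a$ and dilate $\Sigma_a$.
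\end{proof}

\section{Invariant Hypersurfaces in $\R^5$}

Let $\cS\cong\R^5$ be the space of traceless symmetric $3\times3$ matrices, with $\langle\xi,\eta\rangle=\operatorname{tr}(\xi\eta)$. The eigenvalues of $\xi\in\cS$ are denoted by $\xi_1\geq\xi_2\geq\xi_3$. Set
\[ \cC=\{\det\xi>0\}=\{\xi_2<0\},\qquad \Omega=\cC\cap\Sp^4 . \]
The domain $\Omega$ is connected. A unit vector $v\in\R^3$ determines
\[ b=\frac{I-3\,v\otimes v}{\sqrt6},\qquad N_v=\{z\in\cS\mid zv=0\},\qquad E=N_v\oplus\R b, \]
\[ T=E^\perp=\{u\otimes v+v\otimes u\mid u\perp v\}\cong v^\perp . \]
When $\xi_2$ is a simple eigenvalue, we always take for $v$ a corresponding eigenvector. Then $b$, $N_v$, $E$, $T$ depend smoothly on $\xi$, and $\xi=z+\delta b$ with $z\in N_v$. We write $e=z/|z|$ and $\tau=\delta/|z|$. One has
\[ \delta=-\sqrt{3/2}\;\xi_2,\qquad |z|=\frac{\xi_1-\xi_3}{\sqrt2},\qquad \nabla\delta=b,\qquad \nabla|z|=e . \]
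The functions $\delta$, $|z|$, $\tau$ are continuous on $\cC$, and $0<\tau\leq\tau_*:=1/\sqrt3$. Equality $\tau=\tau_*$ holds exactly when $\xi_2=\xi_3$, and $\tau\to0$ at $\partial\Omega$. On $\Omega$ we have $\sqrt3/2\leq|z|\leq1$, and $\tau=\tan\alpha$ with $0<\alpha\leq\pi/6$ gives
\begin{equation}\label{eq4-1}
3\sqrt6\,\det\xi=\sin3\alpha .
\end{equation}

For $Y\in E$ let $R_Y=Y|_{v^\perp}-\langle Yv,v\rangle I$, regarded as a symmetric operator on $T\cong v^\perp$. If $Y=ab+y$ with $y\in N_v$, its eigenvalues are $(\sqrt3\,a\pm|y|)/\sqrt2$. Suppose that $Y(\xi)\in E$ for all $\xi$. Differentiating $Yv=\langle Yv,v\rangle v$ shows that the component of $(dY)v$ in $v^\perp$ is $-R_Y\,dv$. The same holds for $\xi$ itself, so
\begin{equation}\label{eq4-2}
\pr_T\,dY=R_YR_\xi^{-1}\,\pr_T\,d\xi .
\end{equation}

We now introduce a parameter $\lambda\geq1$. For $s=\tan\alpha\in(0,\tau_*]$ define
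\[ \mu(s)=\frac{\cos^3\alpha}{\sin3\alpha\,(\lambda-\log\sin3\alpha)},\qquad
\rho(s)=\int_0^s\sigma\mu(\sigma)\,d\sigma,\qquad
t(s)=\int_s^{\tau_*}\mu+\tau_*\rho(\tau_*). \]
In sections 4--6, the constants $c,C>0$ and those implicit in $\asymp$ never depend on $\lambda$. Put $\ell=\lambda+\log(1/s)$, and note that $\log(1/s)>1/2$. Direct integration gives
\begin{equation}\label{eq4-3}
\mu\asymp\frac1{s\ell},\qquad \rho\leq\frac{Cs}{\ell},\qquad \frac{c\log(1/s)}{\ell}\leq t\leq\frac{C\ell}{\lambda}.
\end{equation}
Consequently
\begin{equation}\label{eq4-4}
\rho\leq Cst,\qquad \mu\leq\frac{Ct}{s},\qquad \mu\rho\,t^2\leq C\lambda^{-2}.
\end{equation}
Moreover $t(s)\to\infty$ as $s\to0$, uniformly for bounded $\lambda$. Since $\rho(\tau_*)\asymp\lambda^{-1}\asymp\int_{1/4}^{\tau_*}\mu$, we also have
\begin{equation}\label{eq4-5}
\sqrt3\,t-\rho=\int_s^{\tau_*}(\sqrt3+\sigma)\mu(\sigma)\,d\sigma,\qquad\mbox{and this is $\geq ct$ for $s\leq\tfrac14$}.
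\end{equation}
Finally, let $\cD=\lambda\,\partial_\lambda$. For $i=1,2$ we have $|\cD^i\mu|\leq\mu$ and $|\cD^i\mu|\leq C\lambda/(s\ell^2)$. As $\int_0^{\tau_*}\lambda\,ds/(s\ell^2)\leq1$, it follows that
\begin{equation}\label{eq4-6}
|\cD^i\rho|\leq\rho,\qquad |\cD^it|\leq\min\{t,C\},\qquad i=1,2 .
\end{equation}

\begin{lemma}\label{Lemma2}
The function $f_0=t(\tau)\,\delta+\rho(\tau)\,|z|$ is smooth on $\cC$, jointly with $\lambda$, and homogeneous of degree one. At points of $\Omega$ with $\tau\geq1/8$, the Hessian $D^2f_0|_{\xi^\perp}$ has signature $(2,2)$, and all its eigenvalues have absolute value $\asymp\lambda^{-1}$.
\end{lemma}

\begin{proof}
On $\Omega$ we have $f_0=u(\alpha):=t\sin\alpha+\rho\cos\alpha$. Using $t'=-\mu$ and $\rho'=s\mu$, we find
\[ u'=t\cos\alpha-\rho\sin\alpha,\qquad u''+u=-\frac1{\sin3\alpha\,(\lambda-\log\sin3\alpha)} . \]
The last right-hand side is even about $\pi/6$, and $u'(\pi/6)=0$ by the definition of $t$. So $u$ extends to a smooth function that is even about $\pi/6$. By Whitney's theorem \cite{Whi}, a smooth even function of $\alpha-\pi/6$ is a smooth function of $(\alpha-\pi/6)^2$. Thus $u$ is a smooth function of $\sin3\alpha$, and $f_0$ is smooth by \eqref{eq4-1}.

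For $\tau<\tau_*$ we have $\nabla f_0=tb+\rho e\in E$. Hence the Hessian preserves $E$ and $T$. At a point of $\Omega$, its eigenvalues on $E\cap\xi^\perp$ are $-\mu/|z|^3$ and $\rho/|z|$. By \eqref{eq4-2}, those on $T$ are
\[ \frac{\sqrt3\,t+\rho}{|z|(\sqrt3\,\tau+1)}>0,\qquad \frac{\sqrt3\,t-\rho}{|z|(\sqrt3\,\tau-1)}<0 . \]
By the identity in \eqref{eq4-5}, the last one is comparable to minus the mean value of $\mu$ on $[\tau,\tau_*]$. This proves the claim for $1/8\leq\tau<\tau_*$, and it extends to $\tau=\tau_*$ by continuity.
\end{proof}

\section{Curvature Estimates for the Sharpened Hypersurfaces}

Fix $p\geq0$ and a linear map $\cS\ni\xi\mapsto A_\xi\in\Sym(\R^p)$ satisfying
\begin{equation}\label{eq5-1}
A_\xi\mbox{ is invertible and }\|A_\xi^{-1}\|\leq C/\delta(\xi)\quad\mbox{for all }\xi\in\cC,
\end{equation}
\begin{equation}\label{eq5-2}
\det A\mbox{ does not vanish identically on any of the planes }N_v .
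\end{equation}
For $p=0$ we set $\det A=1$, and both conditions hold. From now on constants may depend on $A$.

If the unit normal $\eta$ of an immersion $X$ is a local diffeomorphism into $\Sp^4$, then $X$ has local support functions $h$, homogeneous of degree one, with $X=\nabla h(\eta)$. We write $r=D^2h|_{\eta^\perp}$.

\begin{prop}\label{Prop1}
There is a smooth family of immersions $X_\lambda:\Omega\to\cS$, $\lambda\geq1$, whose unit normals $\eta=\eta_\lambda(\xi)$ are local diffeomorphisms, with the following properties.
\begin{enumerate}
\item[(i)] $A_\eta$ is invertible and has the same signature as $A_\xi$.
\item[(ii)] $r$ has signature $(2,2)$, and $0<|\det r|\leq C\lambda^{-2}|\det A_\eta|$.
\item[(iii)] $\|A_\eta^{-1}\|\leq C/\delta(\xi)$ and $|\cD h|+|\cD^2h|\leq C\delta(\xi)$, where $h$ is differentiated with $\eta$ fixed.
\item[(iv)] $|X_\lambda(\xi)|\to\infty$ as $\xi\to\partial\Omega$, uniformly for bounded $\lambda$.
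\end{enumerate}
\end{prop}

\begin{proof}
On $\{\tau\geq1/4\}$ we take $X_\lambda=\nabla f_0$, so that $\eta=\xi$ and $h=f_0$. There (i)--(iii) follow from Lemma \ref{Lemma2}, \eqref{eq4-6} and \eqref{eq5-1}. The work is on $\{\tau\leq1/4\}$, where $R_\xi^{-1}$ and the derivatives of $b$, $e$ and $\pr_T$ are bounded for $|\xi|=1$. All estimates below are at points with $|\xi|=1$. We use a small parameter $\epsilon\in(0,1/8)$, which is fixed in Step 2. Until then the constants do not depend on it.

\medskip
\noindent\emph{Step 1. The construction.}
Let $g=c_0(\det A)^2$, where $c_0>0$ is chosen so that $g\leq1$ on $\Sp^4$. Parametrize the unit circle of $N_v$ by arclength as $e(\theta)$, and set
\[ \psi(\theta)=\frac12\int_0^\pi\sin\vartheta\;g\big(e(\theta+\vartheta)\big)\,d\vartheta,\qquad \Psi\big(a\,e(\theta)\big)=a\,\psi(\theta)\quad(a>0). \]
Since $g$ is even, $\Psi$ does not depend on the parametrization, and
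\begin{equation}\label{eq5-3}
\psi''+\psi=g(e(\theta))\geq0 .
\end{equation}
By \eqref{eq5-2} and compactness, $c\leq\psi\leq1$. Thus $\Psi$ is the support function of a convex subset of the unit disc of $N_v$, and its gradient in $N_v$ has length at most $1$. We regard $\Psi=\Psi(z)$ as a function of $\xi$. It is smooth up to $\tau=0$, and $\pr_E\nabla\Psi\in N_v$.

Choose a smooth nondecreasing function $\chi_0$ with $\chi_0(s)=s^{p+1}$ near $0$ and $\chi_0(s)=1$ for $s\geq1$. Let
\[ \chi(s)=\chi_0(s/\epsilon),\qquad \Psi_s=\chi(s)|z|+(1-\chi(s))\Psi,\qquad \gamma(s)=\int_0^s\sigma(1-\chi)\mu\,d\sigma . \]
We have
\[ J:=\partial_s(s\Psi_s)=\Psi_s+s\chi'(s)\,(|z|-\Psi)\asymp1 . \]
Hence the equation $\delta=s\Psi_s$ defines a smooth function $s=s(\xi)$, homogeneous of degree zero and independent of $\lambda$. It satisfies $s\asymp\delta$ and $|\nabla s|\leq C$. Also $s=\tau$ for $\tau\geq\epsilon$, and $s\leq\epsilon$ for $\tau\leq\epsilon$.

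Fix a cutoff function $\beta$ with $\beta=1$ on $[0,1/8]$ and $\beta=0$ on $[1/5,\infty)$. Define
\[ f=t(s)\,\delta+\rho(s)\,|z|-\beta(\tau)\,\gamma(s)\,(|z|-\Psi),\qquad X=\pr_E\nabla f,\qquad Y=\pr_T\nabla f . \]
For $\tau\geq1/5$ we have $f=f_0$ and $X=\nabla f_0$. So $X=X_\lambda$ is a smooth map on all of $\Omega$.

For $\tau\leq1/8$, the coefficient of $ds$ in $df$ is $\mu\,(s\Psi_s-\delta)=0$. Therefore
\begin{equation}\label{eq5-4}
X=t\,b+(\rho-\gamma)\,e+\gamma\,\pr_E\nabla\Psi\qquad\mbox{for }\tau\leq\tfrac18 .
\end{equation}
In particular $|X|\geq t(s)$ there, which gives (iv). For $1/8\leq\tau\leq1/4$ the factor $\gamma=\gamma(\epsilon)\leq C\epsilon/\lambda$ is constant, so
\begin{equation}\label{eq5-5}
|X-\nabla f_0|+|dX-D^2f_0|\leq C\epsilon/\lambda\qquad\mbox{for }\tfrac18\leq\tau\leq\tfrac14 .
\end{equation}
In both regions $Y=\beta\gamma\,\pr_T\nabla\Psi$.

\medskip
\noindent\emph{Step 2. The normal.}
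The $N_v$-component of \eqref{eq5-4} has length at most $\rho$. Using \eqref{eq4-4}, \eqref{eq4-5} and \eqref{eq5-5}, we obtain for small $\epsilon$
\begin{equation}\label{eq5-6}
R_X\geq ct,\qquad |X|\leq Ct,\qquad |dX|\leq C(\mu+t)\leq Ct/s .
\end{equation}
Define
\[ w=-R_X^{-1}R_\xi Y\in T,\qquad \Gamma(\xi)=\xi+w . \]
Both are homogeneous of degree one, and $w=0$ for $\tau\geq1/5$. Euler's relation gives $\langle X,\xi\rangle=f$, whence $\langle dX,\xi\rangle=\langle Y,d\xi\rangle$. On the other hand, \eqref{eq4-2} gives
\[ \langle dX,w\rangle=\langle d\xi,R_\xi^{-1}R_Xw\rangle=-\langle d\xi,Y\rangle . \]
It follows that
\begin{equation}\label{eq5-7}
\langle dX,\Gamma\rangle=0,\qquad \langle X,\Gamma\rangle=f .
\end{equation}

By \eqref{eq4-3}, $\gamma\leq\rho(\min\{s,\epsilon\})\leq C\min\{s,\epsilon\}/\ell(s)$. Also $\gamma'\leq C/\ell$, and $\gamma'=0$ for $s\geq\epsilon$. Since $s\log(1/s)$ increases on $(0,1/4]$, the lower bound for $t$ in \eqref{eq4-3} yields
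\[ \frac{\gamma}{st}+\frac{\gamma'}{t}\leq\frac{C}{\log(1/\epsilon)} . \]
Now $|Y|\leq C\gamma$ and $|dY|\leq C(\gamma+\gamma')$. Together with \eqref{eq5-6}, this gives
\begin{equation}\label{eq5-8}
\frac{|w|}{s}+|dw|\leq\frac{C}{\log(1/\epsilon)} .
\end{equation}

By \eqref{eq5-1} and \eqref{eq5-8}, we can fix $\epsilon$, independently of $\lambda$, so small that
\[ \|A_\xi^{-1}A_w\|\leq\tfrac12,\qquad |w|+|dw|\leq\tfrac1{100} . \]
We also require that the error in \eqref{eq5-5} be less than half of the smallest absolute value of the eigenvalues in Lemma \ref{Lemma2}.

Then $\Gamma$ is a local diffeomorphism, and so is $\eta=\Gamma/|\Gamma|:\Omega\to\Sp^4$. Define $h$ locally by $h\circ\Gamma=f$. By \eqref{eq5-7}, $\nabla h\circ\Gamma=X$. The matrices $A_{\xi+aw}$, $0\leq a\leq1$, are invertible, which proves (i). They also satisfy
\begin{equation}\label{eq5-9}
\|A_\eta^{-1}\|\leq C/\delta,\qquad |\det A_\eta|\asymp|\det A_\xi| .
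\end{equation}

\medskip
\noindent\emph{Step 3. Proof of} (ii).
We have $dX=D^2h(\Gamma)\,d\Gamma$, where $\Gamma$ is close to $\xi$ and $d\Gamma$ is close to the identity. Hence $|\det r|$ is comparable to the absolute value of the determinant of $\pr_{\xi^\perp}dX$ on $\xi^\perp=(E\cap\xi^\perp)\oplus T$.

When $\xi$ moves inside $E$, the vector $v$ does not change and $X$ is the gradient of $f|_E$. So this linear map is block triangular. Let $Q$ be the Hessian of $f|_E$, restricted to $E\cap\xi^\perp$. By \eqref{eq4-2} and \eqref{eq5-6},
\begin{equation}\label{eq5-10}
|\det r|\asymp|\det Q|\;\frac{\det R_X}{|\det R_\xi|}\asymp t^2\,|\det Q| .
\end{equation}
For $1/8\leq\tau\leq1/4$, Lemma \ref{Lemma2} and \eqref{eq5-5} give $|\det r|\asymp\lambda^{-4}$, while $|\det A_\eta|\geq c$.

For $\tau\leq1/8$ we differentiate \eqref{eq5-4} along $E$. Here $J\,ds=d\delta-s\,d\Psi_s$, where $d\Psi_s$ is taken with $s$ fixed. Using \eqref{eq5-3}, we obtain
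\[ Q=-\frac{\mu}{J}\,(d\delta-s\,d\Psi_s)^2+\omega\,|z|\,d\theta^2,\qquad \omega=\rho-\gamma+\gamma\,g(e). \]
The two covectors in this formula are bounded, linearly independent, and vanish on $\xi$. Moreover $\rho-\gamma=\int_0^s\sigma\chi\mu\,d\sigma$ lies in $(0,\chi(s)\rho]$. Hence
\begin{equation}\label{eq5-11}
0<|\det Q|\leq C\mu\omega\leq C\mu\rho\,\big(s^{p+1}+g(e)\big).
\end{equation}
By \eqref{eq5-1}, $s^{p}\leq C|\det A_\xi|$. Also $A_z=A_\xi(I-\delta A_\xi^{-1}A_b)$, and the second factor is bounded by \eqref{eq5-1}. Therefore $g(e)\leq C|\det A_z|\leq C|\det A_\xi|$.

Combining \eqref{eq5-9}--\eqref{eq5-11} with \eqref{eq4-4}, we conclude that
\[ 0<|\det r|\leq C\mu\rho\,t^2\,|\det A_\eta|\leq C\lambda^{-2}|\det A_\eta| . \]
In particular $X$ is an immersion with unit normal $\eta$. Since $\Omega$ is connected, the signature of $r$ is $(2,2)$ everywhere by Lemma \ref{Lemma2}.

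\medskip
\noindent\emph{Step 4. Proof of} (iii).
The first bound is in \eqref{eq5-9}. The parameter $\lambda$ enters $f$ only through $t$, $\rho$ and $\gamma$, and $|\cD^i\gamma|\leq\gamma$. So \eqref{eq4-6} and the formulae for $f$, $X$, $Y$ give
\[ |\cD f|+|\cD^2f|\leq C\delta,\qquad |\nabla\cD f|\leq C,\qquad |\cD X|\leq Ct,\qquad |\cD Y|\leq C\gamma . \]
By \eqref{eq5-6} it follows that $|\cD w|\leq C\gamma/t\leq C\delta$.

Apply $\cD$ to $h\circ\Gamma=f$. Since $\nabla h\circ\Gamma=X\in E$ and $\cD w\in T$, we get $(\cD h)\circ\Gamma=\cD f$. In particular $|(\nabla\cD h)\circ\Gamma|\leq C$. Applying $\cD$ once more,
\[ (\cD^2h)\circ\Gamma=\cD^2f-\big\langle(\nabla\cD h)\circ\Gamma,\;\cD w\big\rangle . \]
Thus $|\cD h|+|\cD^2h|\leq C\delta$ at $\Gamma$, and by homogeneity at $\eta$.
\end{proof}

\section{Existence of Complete Hypersurfaces in All Dimensions}

\begin{thm}\label{Theorem3}
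Let $A:\cS\to\Sym(\R^p)$ satisfy \eqref{eq5-1} and \eqref{eq5-2}, and suppose that $A_\xi$ has signature $(p/2,p/2)$ on $\cC$. Then there is a proper immersion of $\R^p\times\Omega$ into $\R^{p+5}$ with $|K|\geq1$ and with signature $(2+p/2,\,2+p/2)$.
\end{thm}

\begin{proof}
Let $n=p+4$, and define $q:\R^p\to\cS$ by $\langle q(x),\eta\rangle=\frac12\langle A_\eta x,x\rangle$. For a constant $\Lambda\geq1$ to be chosen, set
\[ \lambda(x)=(1+|x|^2)^{(n+2)/4},\qquad \Phi(x,\xi)=\big(x,\;\Lambda q(x)+X_{\lambda(x)}(\xi)\big). \]
By Proposition \ref{Prop1} (iv), $\Phi$ is proper. Locally we may use $(x,\eta)$ as coordinates. Then $\Phi$ has the form of Lemma \ref{Lemma1}, with
\[ H(x,\eta)=\Lambda\langle q(x),\eta\rangle+h_{\lambda(x)}(\eta). \]
In particular $\Phi$ is an immersion.

The first and second derivatives of $\log\lambda$ are bounded on $\R^p$. Hence Proposition \ref{Prop1} (iii) gives $|D_xh|+|D_x^2h|\leq C\delta$, and
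\[ D_x^2H=\Lambda A_\eta(I+Z),\qquad \|Z\|\leq C/\Lambda . \]
Fix $\Lambda$ so that $\|Z\|\leq1/2$. Then $D_x^2H$ has the signature of $A_\eta$, and
\[ |\det D_x^2H|\geq c\,|\det A_\eta|,\qquad 1+|D_xH|^2\leq C(1+|x|^2). \]
By \eqref{eq2-1} and Proposition \ref{Prop1} (ii),
\[ |K|\geq\frac{c\,\lambda(x)^2}{(1+|x|^2)^{(n+2)/2}}=c>0 . \]
A dilation gives $|K|\geq1$. The signature follows from Lemma \ref{Lemma1} and Proposition \ref{Prop1} (i), (ii).
\end{proof}

We need two choices of $A$.

\begin{lemma}\label{Lemma3}
A map $A$ as in Theorem \ref{Theorem3} exists for $p=4j$ and for $p=18+4j$, for every $j\geq0$.
\end{lemma}

\begin{proof}
The case $p=0$ is trivial. The hypotheses are preserved under direct sums, so it suffices to treat $p=4$ and $p=18$.

For $p=4$, fix a unit vector $v_0\in\R^3$ and consider the plane
\[ \Pi=\{u\otimes v_0+v_0\otimes u\mid u\perp v_0\}\subset\cS . \]
Let $\pi$ be the orthogonal projection onto $\Pi^\perp\cong\R^3$, and put $A_\xi=P_{\pi\xi}$, with $P$ as in \eqref{eq2-2} for $m=2$, $j=1$. Every matrix in $\Pi$ has middle eigenvalue $0$. Hence $|\xi_2|\leq|\pi\xi|$, which gives \eqref{eq5-1}. The matrices in $\Pi$ have no common null vector. So $N_v\neq\Pi$ for all $v$, which gives \eqref{eq5-2}.

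For $p=18$, we first find a linear map $B:\cS\to\Sym(\R^3)$ such that $\det B$ does not vanish identically on any $N_v$. Let $\mathcal{Z}$ be the set of pairs $(B_1,B_2)\in\Sym(\R^3)^2$ whose span consists of singular matrices. We claim that $\dim\mathcal{Z}\leq9$. The pairs with $\operatorname{rank}B_1\leq1$ form a set of dimension $3+6$. The matrices $B_1$ of rank $2$ form a set of dimension $5$. If $u$ spans the kernel of such a $B_1$, then $B_2$ must satisfy $\langle B_2u,u\rangle=0$ and $\det B_2=0$, which leaves at most $4$ dimensions. This proves the claim.

Thus, for each $v$, the maps $B$ with $\det B\equiv0$ on $N_v$ form an algebraic set of codimension at least $3$. As $v$ ranges over a surface, their union is a semialgebraic set of positive codimension. Choose $B$ outside it, and define on $(\R^3\otimes\R^3)^2$
\[ A_\xi=\begin{pmatrix}\xi\otimes I & I\otimes B_\xi\\ I\otimes B_\xi & -\xi\otimes I\end{pmatrix}. \]
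The blocks commute. So the eigenvalues of $A_\xi$ are $\pm(\xi_i^2+\beta_k^2)^{1/2}$, where $\beta_1,\beta_2,\beta_3$ are the eigenvalues of $B_\xi$. On $\cC$ we have $|\xi_i|\geq|\xi_2|>0$ for all $i$. This gives \eqref{eq5-1} and the signature $(9,9)$. Finally, $A_z$ is invertible whenever $B_z$ is, which gives \eqref{eq5-2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem1}]
If $n$ is odd, use Theorem \ref{Theorem2} with $m=1$. Reversing the orientation changes the sign of $K$, so we may arrange that $K\leq-1$. If $n\equiv2\pmod4$ and $n\geq6$, use Theorem \ref{Theorem2} with $m=2$. If $4\mid n$, use Theorem \ref{Theorem3} and Lemma \ref{Lemma3} with $p=n-4$. This proves the first assertion for all $n\geq3$.

If $n=22+4j$ with $j\geq0$, use Theorem \ref{Theorem3} and Lemma \ref{Lemma3} with $p=18+4j$. The number of negative principal curvatures is then $11+2j$, which is odd. Hence $K\leq-1$.
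\end{proof}

\end{document}
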